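\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ud}{\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Point spectrum at zero Lyapunov exponent]{Point spectrum at zero Lyapunov exponent for smooth quasiperiodic operators and a question of Damanik}
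\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For one-dimensional ergodic Schr\"odinger operators, almost sure localization is usually accompanied by a positive Lyapunov exponent. Damanik asked whether, almost surely, the set where the exponent vanishes contains no eigenvalues. We show that the answer is negative even for one-frequency quasiperiodic operators with $C^\infty$ potentials. For every Diophantine frequency we construct a smooth potential and a Cantor set of energies, carrying an arbitrarily large share of the density of states, on which the Lyapunov exponent is zero and the spectrum is almost surely pure point. The eigenfunctions are uniformly localized, so dynamical localization holds as well. The proof prescribes the eigenvalue, as a function of the phase, to be a devil's staircase whose steps are fitted to the continued fraction expansion of the frequency.
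\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

The Lyapunov exponent divides the spectrum of a one-dimensional ergodic Schr\"odinger operator into two parts:
\begin{enumerate}
\item the energies where it is positive, at which one expects localization;
\item the set $\cZ$ where it vanishes, which by Kotani theory is an essential support of the absolutely continuous spectrum.
\end{enumerate}

For quasiperiodic operators with Diophantine frequency, the first expectation has been confirmed for analytic potentials \cite{BG,GJ}, for large smooth potentials of cosine type \cite{Si,FSW,FV}, and for monotone potentials \cite{JK,JLS}. About the second part, Kotani theory says nothing on subsets of zero Lebesgue measure. In his survey \cite{Da}, Damanik posed the problem of proving or disproving that an ergodic Schr\"odinger operator almost surely has no eigenvalues in $\cZ$.

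This is conjectured to be true for analytic one-frequency potentials, and it is known for the critical almost Mathieu operator and related self-dual models; see \cite{Ji} and the survey \cite{MJ}. In the other direction, Damanik and Gorodetski \cite{DG} obtained point spectrum without positivity of the exponent for exceptional elements of limit-periodic hulls. Here we show that the almost sure statement is false, and that neither smoothness of the potential nor a Diophantine condition on the frequency can save it.

We consider the operators on $\ell^2(\Z)$ given by
\begin{equation}\label{eq_H}
(H_\theta u)(n)=u(n+1)+u(n-1)+V(\theta+n\alpha)u(n),\qquad \theta\in\T:=\R/\Z .
\end{equation}
The frequency $\alpha$ is \emph{Diophantine}: for some $\kappa>0$ and $\tau\geq1$,
\begin{equation}\label{eq_dc}
\|l\alpha\|:=\dist(l\alpha,\Z)\geq\kappa|l|^{-\tau},\qquad l\in\Z\setminus\{0\}.
\end{equation}
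We write $L(E)$ for the Lyapunov exponent, $|\cdot|$ for Lebesgue measure, and
\[
\cN(B):=\int_\T\langle\delta_0,1_B(H_\theta)\delta_0\rangle\,\ud\theta
\]
for the density of states measure. Our main result is the following.

\begin{theorem}\label{thm_main}
Let $\alpha$ be Diophantine and $\eta>0$. There exist $V\in C^\infty(\T,\R)$, a Cantor set $\cE\subset\R$, and constants $C,\sigma>0$ with the following properties.
\begin{itemize}
\item[(i)] $\cN(\cE)>1-\eta$.
\item[(ii)] For a.e.\ $\theta$, the range of $1_\cE(H_\theta)$ has an orthonormal basis of eigenvectors of $H_\theta$, and their eigenvalues are dense in $\cE$. Each of these eigenvectors $u$ satisfies, for some $m\in\Z$,
\[
|u(n)|\leq C\exp(-|n-m|^\sigma),\qquad n\in\Z ,
\]
and different eigenvectors have different centers $m$.
\item[(iii)] $L(E)=0$ for every $E\in\cE$.
\end{itemize}
\end{theorem}

Expanding in the eigenbasis, we see that even a uniform version of dynamical localization does not force the exponent to be positive.

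\begin{coro}\label{coro_dyn}
For $V$ and $\cE$ as in Theorem \ref{thm_main} there is $C'>0$ such that, for a.e.\ $\theta$ and all $m,n\in\Z$,
\[
\sup_{t\in\R}\left|\langle\delta_m,\mathrm{e}^{-itH_\theta}1_\cE(H_\theta)\delta_n\rangle\right|\leq C'\exp\left(-\tfrac12|m-n|^\sigma\right).
\]
\end{coro}

\begin{remark}
\begin{enumerate}
\item Some arithmetic assumption is necessary. By Gordon's lemma \cite{Go}, a smooth potential has no eigenvalues at all if $\alpha$ is sufficiently Liouville.
\item The theorem shows that the conjecture mentioned above does not extend from analytic to $C^\infty$ potentials. It does not bear on the analytic case itself.
\item The set $\cE$ has Hausdorff dimension zero, see Sec.~\ref{sec_point}. We make no claim about the spectrum outside $\cE$.
\end{enumerate}
\end{remark}

The proof uses two known ideas. The first, due to Craig \cite{Cr} and P\"oschel \cite{Po}, is to prescribe the eigenvalues and then solve for the potential. The second is that flat pieces in a smooth cocycle can lower its Lyapunov exponent. Wang and You \cite{WY} used this to produce discontinuities of the exponent; see also \cite{GWYZ,XZ}. We have to lower the exponent all the way to zero, at uncountably many energies at once, while keeping eigenfunctions alive for a set of phases of positive measure.

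To do so, we make the eigenvalue attached to the origin a staircase function of $\theta$. At the $j$-th scale its plateaus have length about $1/N_j$, where $N_j$ is a continued fraction denominator of $\alpha$. A function on the circle must also descend somewhere, and the descending branch causes resonances. We place the jumps of the staircase along the orbit of that branch, so that no plateau has to be discarded on its account.

Each plateau is then cut into a finer staircase. If the new steps have height $\exp(-N_j/j)$, the exponent drops by an amount of order $1/j$. Such steps are still far larger than the tunneling amplitude between resonant sites, as long as solutions decay at a rate of at least $j^{-1/2}$. We use them whenever the decay rate can afford it, and use higher steps otherwise. Since $\sum1/j$ diverges, the exponent vanishes in the limit.

The paper is organized as follows. Sec.~\ref{sec_prescribe} shows how to prescribe a finite volume eigenvalue by a small smooth change of the potential. Sec.~\ref{sec_stairs} introduces the staircases and the inductive hypotheses, and verifies the latter at the first scale. The inductive step is carried out in Sec.~\ref{sec_step}. Parts (i) and (ii) of Theorem \ref{thm_main} are proven in Sec.~\ref{sec_point}, and part (iii) in Sec.~\ref{sec_LE}. Two standard lemmas are proven in Appendix \ref{app}.

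\section{Prescribing an eigenvalue as a function of the phase}\label{sec_prescribe}

It is convenient to multiply (\ref{eq_H}) by a constant $\eps\in(0,1/2)$. Thus, from now on,
\[
(H_\theta u)(n)=\eps u(n+1)+\eps u(n-1)+v(\theta+n\alpha)u(n),
\]
and the potential in Theorem \ref{thm_main} will be $V=v/\eps$. For a matrix $X$, we denote by $\|X\|$ the supremum of its absolute row sums. If $X$ is symmetric, this bounds its norm on $\ell^1$ and on $\ell^2$.

\subsection{Dirichlet problems}
Fix $v$, $\theta$ and an energy $x\in\R$. For an open interval $(m,m')$ of integers, let $\cD_{(m,m')}$ be the determinant of the restriction of $\eps^{-1}(H_\theta-x)$ to $(m,m')$.

Given an integer $\ell\geq2$, let $G$ be the inverse, assumed to exist, of the restriction of $H_\theta-x$ to $(-\ell,\ell)\setminus\{0\}$. All such inverses are extended by zero. We set
\[
\ph:=\delta_0-\eps G(\delta_1+\delta_{-1}),\qquad a:=((H_\theta-x)\ph)(0),\qquad b:=|\ph(\ell-1)|+|\ph(1-\ell)| ,
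\]
and call $G,\ph,a,b$ the \emph{box quantities} of radius $\ell$. By definition and by Cramer's rule,
\begin{gather}
(H_\theta-x)\ph=a\delta_0+\eps\ph(\ell-1)\delta_\ell+\eps\ph(1-\ell)\delta_{-\ell},\label{eq_residual}\\
b=|\cD_{(0,\ell)}|^{-1}+|\cD_{(-\ell,0)}|^{-1}.\label{eq_b}
\end{gather}
Thus $a=0$ means that $\ph$ is an eigenvector of the restriction of $H_\theta$ to $(-\ell,\ell)$.

Let $\tilde\ph,\tilde a$ belong to a second triple $(\tilde v,\tilde\theta,\tilde x)$. Pairing (\ref{eq_residual}) with $\tilde\ph$, and vice versa, gives
\begin{equation}\label{eq_adiff}
a-\tilde a=\sum_n\ph(n)\tilde\ph(n)\left[v(\theta+n\alpha)-\tilde v(\tilde\theta+n\alpha)-(x-\tilde x)\right].
\end{equation}

\begin{lemma}\label{lem_pert}
Let $X$ be the restriction of $H_\theta-x$ to a set of sites, with $\|X^{-1}\|\leq M$. Let $W$ be diagonal with $\|W\|\leq\zeta\leq1/(4M)$.
\begin{itemize}
\item[(a)] $\|(X+W)^{-1}\|\leq2M$.
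\item[(b)] On a connected component with $n$ sites, $\det(X+W)=\mathrm{e}^y\det X$ with $|y|\leq2nM\zeta$.
\item[(c)] If $X^{-1}=G$, then adding $W$ changes $\ph$ by at most $2M\zeta\|\ph\|_1$ in $\ell^1$.
\end{itemize}
The same holds if the entries of $W$ lie in a commutative unital real Banach algebra.
\end{lemma}

Next, let $S\subset\Z$ meet every sufficiently long interval. Let $G_S$ be the inverse, assumed to exist, of the restriction of $H_\theta-x$ to $\Z\setminus S$. The Schur complement
\[
F:=1_S\left[(H_\theta-x)-(H_\theta-x)G_S(H_\theta-x)\right]1_S
\]
is a symmetric matrix indexed by $S$, which only couples consecutive sites of $S$. We write $F_T$ for its restriction to $T\subset S$.

\begin{lemma}\label{lem_schur}
\begin{itemize}
\item[(a)] If $F_T$ is invertible, then
\[
\|G_{S\setminus T}\|\leq\|G_S\|+(1+\|G_S\|)^2\|F_T^{-1}\| .
\]
If $m_0<\dots<m_k$ are consecutive sites of $S$ and $T=\{m_1,\dots,m_{k-1}\}$, then
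\[
\cD_{(m_0,m_k)}=\det(\eps^{-1}F_T)\prod_{i=1}^k\cD_{(m_{i-1},m_i)} .
\]
\item[(b)] If $S\cap[m-\ell,m+\ell]=\{m\}$ and $a,b$ are the box quantities at the phase $\theta+m\alpha$, then
\[
|F(m,m)-a|+\sum_{m'\neq m}|F(m,m')|\leq\|G_S\|\,b .
\]
\item[(c)] If $G',\ph',a'$ are the box quantities of a radius $\ell'>\ell$, then
\[
\|\ph'-\ph\|_1\leq\|G'\|\,b,\qquad |a'-a|\leq\|G'\|\,b .
\]
This also holds over a commutative unital real Banach algebra.
\end{itemize}
\end{lemma}

\subsection{The inverse problem}
For $h>0$ and a function $f$ which is smooth near $\theta$, let
\[
|f|_{\theta,h}:=\sum_{r\geq0}\frac{h^r}{(r!)^2}|f^{(r)}(\theta)|,\qquad \osc_{\theta,h}f:=|f|_{\theta,h}-|f(\theta)|,\qquad \|f\|_h:=\sup_{\theta\in\T}|f|_{\theta,h}.
\]
By the Leibniz rule, $|\cdot|_{\theta,h}$ is submultiplicative. So the formal Taylor series at $\theta$ of finite norm form a Banach algebra, and so do the real functions on $\T$ with $\|f\|_h<\infty$. Clearly,
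\begin{equation}\label{eq_osc}
\osc_{\theta,h}f\leq(h/\tilde h)\,|f|_{\theta,\tilde h}\qquad\mbox{for }h\leq\tilde h .
\end{equation}

Fix a nondecreasing function $\Upsilon$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, with $|\Upsilon^{(r)}|\leq C^r(r!)^2$. All cutoff functions and staircases below are assembled from rescaled copies of $\Upsilon$. A cutoff $0\leq\chi\leq1$ whose transitions have width $\mu$ then satisfies $\|\chi\|_h\leq2$ once $h/\mu$ is small.

\begin{prop}\label{prop_inverse}
Let $\Omega\subset\T$ be a finite union of disjoint closed arcs, and let $\chi$ vanish outside $\Omega$ with $\|\chi\|_h\leq2$. Let $x(\cdot)$ and $f$ be smooth functions on $\Omega$, and write $a[u](\theta)$ for the box quantity $a$ at $(u,\theta,x(\theta))$. Let $M\geq200$ and $\xi\leq M^{-2}$. Assume that $\osc_{\theta,h}v\leq M^{-2}$ on $\T$, and that for $\theta\in\Omega$, with the box quantities taken at $(v,\theta,x(\theta))$,
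\[
\|G\|\leq M,\qquad\|\ph-\delta_0\|_1\leq\tfrac18,\qquad\osc_{\theta,h}x\leq M^{-2},\qquad|f|_{\theta,h}\leq\xi .
\]
Then there is $w$ with $\|w\|_h\leq4\xi$ such that $a[v+w]=a[v]+f$ on $\{\chi=1\}$.
\end{prop}

\begin{proof}
Let $\|w\|_h\leq4\xi$ and $\theta\in\Omega$. Regard the matrix $H-x$ with potential $v+w$ as a matrix of Taylor series at $\theta$. It differs from the numerical matrix at $(v,\theta,x(\theta))$ by a diagonal matrix of norm at most $6M^{-2}$. By Lemma \ref{lem_pert}, the corresponding box solution $\ph_w$ satisfies $\sum_{n\neq0}|\ph_w(n)|_{\theta,h}\leq1/4$.

Define $\Psi(w):=\chi\cdot(f+w-a[v+w]+a[v])$. Since $\ph_w(0)=1$, (\ref{eq_adiff}) gives
\[
\Psi(w)-\Psi(\tilde w)=-\chi\sum_{n\neq0}\ph_w(n)\ph_{\tilde w}(n)\,(w-\tilde w)(\cdot+n\alpha).
\]
Hence $\Psi$ has Lipschitz constant at most $1/8$. As $\|\Psi(0)\|_h\leq2\xi$, it has a fixed point in the ball of radius $4\xi$. Where $\chi=1$, the fixed point equation is the asserted identity.
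\end{proof}

\section{Staircases adapted to the rotation}\label{sec_stairs}

\subsection{Partitions}
We recall three standard facts, see \cite[Ch.~2]{KN}. If $N\geq2$ is a continued fraction denominator of $\alpha$, then $\|l\alpha\|>1/(2N)$ for $0<|l|<N$, and any $N$ consecutive points of an orbit cut $\T$ into arcs of length less than $2/N$. By (\ref{eq_dc}), the next denominator is at most $N^\tau/\kappa$. Finally, Koksma's inequality and the discrepancy bound implied by (\ref{eq_dc}) give, for $g$ of bounded variation,
\begin{equation}\label{eq_koksma}
\Big|\frac1n\sum_{l=0}^{n-1}g(\theta+l\alpha)-\int_\T g\Big|\leq C\Var(g)\,n^{-1/(2\tau)} .
\end{equation}
In particular, every orbit segment of length $C|I|^{-2\tau}$ meets a given arc $I$. Throughout, $C$ denotes constants which depend only on $\alpha$ and $\Upsilon$.

Let $N$ be a large denominator, $\mu:=N^{-2}$, and $c\in\T$. Cut $\T$ at the points $c+l\alpha$, $-N/2<l\leq N/2$, and divide each resulting arc into eight equal parts. This yields a family $\cP(c,N)$ of closed arcs $P_1,\dots,P_{8N}$, numbered in increasing order starting from $c$, with
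\[
\frac1{16N}<|P_i|<\frac1{4N}.
\]
For $P\in\cP(c,N)$ put
\[
P^{(k)}:=\{\theta\in P:\dist(\theta,\partial P)\geq k\mu\},\qquad K:=[c-\mu,c+\mu].
\]
The arcs $P^{(2)}$ and $K$ are disjoint. For $0<|l|\leq N/3$ we have $\|l\alpha\|>1/(2N)$, and $c\pm l\alpha$ are cut points. Therefore, for such $l$,
\begin{equation}\label{eq_sep}
\begin{aligned}
\theta\in P^{(2)}&\ \Longrightarrow\ \dist(\theta+l\alpha,P)>4\mu\ \mbox{ and }\ \theta+l\alpha\notin K,\\
\theta\in K&\ \Longrightarrow\ \theta+l\alpha\notin P^{(2)}\cup K .
\end{aligned}
\end{equation}

The \emph{staircase} $s=s_{c,N}$ is the smooth nondecreasing function on the arc $\T\setminus\{c\}$ defined as follows. It equals $2i$ on $P_i^{(4)}$. It equals $2i-1$ on the left component of $P_i\setminus P_i^{(3)}$, and $2i+1$ on the right one. On the remaining intervals, of length $\mu$, it is a shifted copy of $\Upsilon(\cdot/\mu)$. Thus
\begin{equation}\label{eq_stairs}
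|s-2i|\geq1\mbox{ off }P_i^{(3)},\qquad |s(\theta)-2i|\geq2\mbox{ if }\dist(\theta,P_i)\geq4\mu,
\end{equation}
and $|s|_{\theta,h}\leq17N$ for $h\leq N^{-3}$.

\subsection{Scales and cells}
The scales are indexed by $j\geq j_0:=10^6$. Let $N_*=N_{j_0}$ be a denominator, sufficiently large in terms of $\alpha$ and $\eta$, and put $\eps:=N_*^{-10}$. Choose denominators $N_{j+1}$ with
\[
\exp\big(\sqrt{N_j}\big)\leq N_{j+1}\leq\exp\big(2\tau\sqrt{N_j}\big),
\]
and define
\begin{gather*}
\mu_j:=N_j^{-2},\qquad M_{j_0}:=N_*^5,\qquad M_{j+1}:=\exp(2N_j/j),\qquad h_j:=M_j^{-10},\\
\omega_j:=\exp\big(-\tfrac12N_j^{2/3}\big),\qquad \xi_j:=\exp\Big(-\frac{N_j}{9\sqrt j}\Big),\qquad t_j:=\exp\Big(-\frac{N_j}{8\sqrt j}\Big).
\end{gather*}
By (\ref{eq_koksma}), we may also choose integers $\ell_j$ with
\begin{equation}\label{eq_ell}
N_j/8\leq\ell_j\leq N_j/6,\qquad\|\ell_{j+1}\alpha\|\leq\mu_j/4 .
\end{equation}

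When $j$ is fixed we drop the index, and we mark quantities of scale $j+1$ by a prime. We have $N\geq j^{10}$ and $\log M\leq(\log N)^2$. So in the list
\begin{equation}\label{eq_order}
MN,\qquad N',\qquad \omega^{-1},\qquad M',\qquad (\omega')^{-1},
\end{equation}
each term exceeds any fixed power of the preceding one, once $N_*$ is large. Moreover, $j\geq10^6$ implies
\begin{equation}\label{eq_xi}
CM't\leq\xi,\qquad 4(M')^{10}\xi\leq\exp\Big(-\frac N{12\sqrt j}\Big).
\end{equation}
All comparisons of size below follow from (\ref{eq_order}) and (\ref{eq_xi}).

\begin{definition}\label{def_cell}
A \emph{cell} of scale $j$ consists of a point $c\in\T$, an arc $P\in\cP(c,N)$, an energy $E$, a step height $d\in[M^{-1/2},1]$, and a smooth nondecreasing function $e$ on $P^{(2)}$ such that
\[
e=E\mbox{ on }P^{(4)},\qquad|e-E|\leq d,\qquad|e|_{\theta,h}\leq M .
\]
We refer to a cell by its arc $P$, and set
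\[
J:=P^{(3)},\qquad R:=J\cup K,\qquad S(\theta):=\{n\in\Z:\theta+n\alpha\in R\}.
\]
We call $(\theta,x)$ a \emph{test pair} of the cell if either $\theta\in P^{(2)}$ and $|x-E|\leq3d/2$, or $\theta\in K$ and $x=E$.
\end{definition}

The arc $P^{(4)}$ is the plateau at height $E$, while $K$ will contain the point where the descending branch crosses this height. Let $r(\theta)$ be the first return time of $\theta\in R$ to $R$. By (\ref{eq_sep}) and (\ref{eq_koksma}),
\begin{equation}\label{eq_return}
N/3<r(\theta)\leq CN^{2\tau}.
\end{equation}
Given a potential $v_j$, the \emph{rate} of the cell is
\begin{equation}\label{eq_rate}
\lambda(P):=\int_\T g,\qquad g(\theta):=1_R(\theta)\log|\cD_{(0,r(\theta))}| ,
\end{equation}
with the determinant taken at $(v_j,\theta,E)$.

We will construct potentials $v_j$, and finite families of cells of scale $j$ whose arcs have disjoint interiors, satisfying the hypotheses below. In them, the potential is $v_j$, the box radius is $\ell_j$, and
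\[
\varrho_j:=8\eps+\sum_{j_0\leq i<j}N_i^{-3}\leq N_*^{-2}.
\]
\begin{itemize}
\item[(H1)] $\|v_j\|_h\leq M$ and $\|v_j-v_{j_0}\|_{C^1}\leq\varrho_j$.
\item[(H2)] For every cell and every $\theta\in\T$, $\|G_{S(\theta)}\|\leq M$ at the energy $E$.
\item[(H3)] At every test pair, $\|G\|\leq M$, $\|\ph-\delta_0\|_1\leq\varrho_j$, and $b\leq2t$.
\item[(H4)] For every cell, $a(\theta,e(\theta))=0$ on $J$, and $a(c',E)=0$ for some $c'$ with $|c'-c|\leq\mu/2$.
\item[(H5)] For every cell, $\lambda(P)\geq j^{-1/2}$.
\end{itemize}

\subsection{Warm-up: The first scale}
Let $N=N_*$, $c=0$ and $s=s_{0,N}$. Let $\chi$ be a cutoff which equals $1$ on $K$ and vanishes outside $[-2\mu,2\mu]$. Set
\[
v_{j_0}(\theta):=(1-\chi(\theta))s(\theta)+\chi(\theta)\big(8N+1-24N^3\theta\big),\qquad|\theta|\leq1/2 .
\]
This function climbs the staircase and comes down again inside $K$. The cells are the arcs $P_i\in\cP(0,N)$, with $E=2i$, $d=1$ and $e=s$.

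Off $K$ we have $|v_{j_0}-E|\geq|s-E|$. By (\ref{eq_sep}) and (\ref{eq_stairs}), all matrices which are inverted in (H2) and (H3) therefore have diagonal entries of modulus at least $1/2$. Their inverses have norm at most $3$, so $\|\ph-\delta_0\|_1\leq6\eps$, and each determinant $\cD$ over $n$ sites has modulus at least $(3\eps)^{-n}$.

At $x=e(\theta)$ we have $a=\eps\ph(1)+\eps\ph(-1)$, and hence $|a|_{\theta,h}\leq C\eps^2$ on each $P^{(2)}$. Proposition \ref{prop_inverse}, applied with $\Omega=\bigcup P^{(2)}$ and $f=-a$, makes $a(\theta,e(\theta))$ vanish on all the arcs $J$. It changes the potential by at most $C\eps^2$ in $\|\cdot\|_{N^{-6}}$, where we use the proposition with $N^{-6}$ in place of $h$ and $200$ in place of $M$. We keep the name $v_{j_0}$ for the corrected potential. The inverses now have norm at most $4$, and (H1), (H2), (H3) and (H5) follow. The function $a(\cdot,E)$ changes sign on $[-\mu/2,\mu/2]$, because $v_{j_0}$ falls there from about $20N$ to about $-4N$. This gives (H4).

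We have $|v_{j_0}'|\leq CN_*^3$ everywhere, and $v_{j_0}'\leq-23N_*^3$ on the first arc $K$. All later arcs $K$ will lie inside the first one. By (\ref{eq_adiff}), (H1) and (H3), it follows that at every scale
\begin{equation}\label{eq_slope}
\partial_\theta a(\theta,E)=\sum_n\ph(n)^2v_j'(\theta+n\alpha)\leq-1,\qquad\theta\in K .
\end{equation}

\section{The inductive step}\label{sec_step}

Assume (H1)--(H5) at scale $j$. We change the potential twice. The first change cuts each plateau into a finer staircase. The second, which is much smaller, compensates for the passage to the larger box.

\subsection{Cutting the plateaus}
Call a cell $P$ \emph{active} if $\lambda(P)\geq2j^{-1/2}$, and set
\begin{equation}\label{eq_dprime}
d':=\begin{cases}\exp(-N/j)&\mbox{if $P$ is active,}\\ \exp(-N^{2/3})&\mbox{otherwise.}\end{cases}
\end{equation}
In both cases $(M')^{-1/2}\leq d'\leq\omega^2$. With $c'$ from (H4), define
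\[
e':=e+d's_{c',N'}\qquad\mbox{on }P^{(2)}.
\]
This function is smooth and nondecreasing, since $c'\notin P^{(2)}$.

The \emph{children} of $P$ are the arcs $P'=P_i\in\cP(c',N')$ contained in $P^{(4)}$. Each becomes a cell of scale $j+1$, with the point $c'$, the energy $E':=E+2id'$, the step height $d'$, and the restriction of $e'$. Note that
\begin{equation}\label{eq_Eprime}
R'\subset R,\qquad|E'-E|\leq16N'd'\leq\omega .
\end{equation}
Since $e$ is nondecreasing and equals $E$ on $P'$, the functions $e-E$ and $s_{c',N'}-2i$ never have opposite signs. So (\ref{eq_stairs}) gives, for $\theta\in J$,
\begin{equation}\label{eq_detune}
|e'(\theta)-E'|\geq d'\mbox{ if }\theta\notin J',\qquad |e'(\theta)-E'|\geq2d'\mbox{ if }\dist(\theta,P')\geq4\mu' .
\end{equation}

We now apply Proposition \ref{prop_inverse} to $v_j$, with box radius $\ell$ and with $\tilde h:=(N')^{-3}$ in place of $h$. We take $\Omega=\bigcup P^{(2)}$, a cutoff equal to $1$ on $\bigcup J$, and
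\[
x=e',\qquad f(\theta)=a(\theta,e(\theta))-a(\theta,e'(\theta)).
\]
The pairs $(\theta,e'(\theta))$ are test pairs, so (H3) applies to them. By (\ref{eq_osc}), the oscillations of $v_j$, $e$ and $e'$ at scale $\tilde h$ are at most $M^{11}\tilde h+\omega\leq M^{-2}$. By (\ref{eq_adiff}) and Lemma \ref{lem_pert}(c), $|f|_{\theta,\tilde h}\leq CN'd'\leq\omega/4$. In view of (H4), we obtain a potential $\tilde v$ with
\begin{equation}\label{eq_vtilde}
\|\tilde v-v_j\|_{\tilde h}\leq\omega,\qquad a(\theta,e'(\theta))=0\ \mbox{ for the potential $\tilde v$ and all $\theta\in\textstyle\bigcup J$.}
\end{equation}

\subsection{Removing the sites which are no longer resonant}
In this subsection we fix a cell $P$, a child $P'$, a phase $\theta$, and a potential $u$ and an energy $x$ with
\begin{equation}\label{eq_ux}
\|u-\tilde v\|_\infty\leq5\xi,\qquad|x-E'|\leq3d'/2 .
\end{equation}
Then $\|u-v_j\|_\infty+|x-E|\leq4\omega$. By Lemma \ref{lem_pert}, at $(u,x)$ we still have $\|G_{S(\theta)}\|\leq2M$. For the same reason, at all phases in $P^{(2)}\cup K$ the box quantities of radius $\ell$ satisfy $\|\ph-\delta_0\|_1\leq1/8$ and $b\leq4t$.

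Write $S=S(\theta)$. Call $m\in S$ \emph{removable} if the phase $\vartheta=\theta+m\alpha$ either lies in $K\setminus K'$, or lies in $J$ and satisfies $|e'(\vartheta)-x|\geq d'/2$. By (\ref{eq_detune}) and by (\ref{eq_sep}) at scale $j+1$:
\begin{itemize}
\item[(R1)] If $x=E'$, all sites of $S\setminus S'(\theta)$ are removable.
\item[(R2)] If $(\theta,x)$ is a test pair of $P'$, all $m\in S$ with $0<|m|\leq N'/3$ are removable. Moreover, $0$ and $\pm\ell'$ belong to $S$, by (\ref{eq_ell}).
\end{itemize}

\begin{lemma}\label{lem_remove}
If $m$ is removable, then
\begin{equation}\label{eq_dominant}
|F(m,m)|\geq d'/4,\qquad\sum_{m'\neq m}|F(m,m')|\leq d'/8 .
\end{equation}
For every set $T$ of removable sites, $\|F_T^{-1}\|\leq8/d'$ and $\|G_{S\setminus T}\|\leq M'$.
\end{lemma}

\begin{proof}
By (\ref{eq_return}), Lemma \ref{lem_schur}(b) applies, and its error term is at most $8Mt\leq\xi$. Since $\xi$ is much smaller than $d'$, it suffices for (\ref{eq_dominant}) to show that $|a|\geq d'/3$ at $(u,\vartheta,x)$.

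If $\vartheta\in J$, we compare with $(\tilde v,\vartheta,e'(\vartheta))$, where $a$ vanishes by (\ref{eq_vtilde}). Both box solutions are within $1/8$ of $\delta_0$, so (\ref{eq_adiff}) gives
\[
|a|\geq\tfrac{63}{64}|e'(\vartheta)-x|-10\xi\geq d'/3 .
\]
If $\vartheta\in K\setminus K'$, then $|a|\geq\mu'$ at $(v_j,\vartheta,E)$, by (H4) and (\ref{eq_slope}). By (\ref{eq_adiff}), at $(u,\vartheta,x)$ we have $|a|\geq\mu'-8\omega\geq d'/3$.

The bound on $F_T^{-1}$ follows from (\ref{eq_dominant}) by a Neumann series. Lemma \ref{lem_schur}(a) then gives $\|G_{S\setminus T}\|\leq CM^2/d'\leq M'$.
\end{proof}

The next lemma measures how much growth is lost in this removal.

\begin{lemma}\label{lem_growth}
Let $m<m'$ be sites of $S$ with $m'-m\geq N'/8$, and suppose that all sites of $S\cap(m,m')$ are removable. Then, at $(u,\theta,x)$,
\[
\log|\cD_{(m,m')}|\geq(j+1)^{-1/2}(m'-m).
\]
\end{lemma}

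\begin{proof}
We first bound the variation of the function $g$ in (\ref{eq_rate}). By (\ref{eq_return}), $R$ is a union of at most $CN^{2\tau}$ arcs on which $r$ is constant. On each of them, (H1) and (H2) give $|g|\leq Cr\log M$ and $|g'|\leq rM\|v_j'\|_\infty$. Hence $\Var(g)\leq MN^C$, and (\ref{eq_koksma}) yields
\[
\sum_{m\leq n<m'}g(\theta+n\alpha)\geq(\lambda(P)-N^{-1})(m'-m).
\]

The left side is the sum of $\log|\cD|$ over the gaps of $S$ between $m$ and $m'$, taken at $(v_j,E)$. By Lemma \ref{lem_pert}(b), passing to $(u,x)$ changes it by at most $8M\omega(m'-m)$. The set $T=S\cap(m,m')$ has at most $3(m'-m)/N$ elements, and all eigenvalues of $F_T$ have modulus at least $d'/8$. So Lemma \ref{lem_schur}(a) gives
\[
\frac{\log|\cD_{(m,m')}|}{m'-m}\geq\lambda(P)-\frac2N-\frac3N\log\frac8{d'} .
\]
If $P$ is active, the right side is at least $2j^{-1/2}-4/j$. Otherwise it is at least $j^{-1/2}-4N^{-1/3}$, by (H5). Both numbers exceed $(j+1)^{-1/2}$.
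\end{proof}

\subsection{Passing to the larger box}
Let $G',\ph',a',b'$ denote the box quantities of radius $\ell'$. Let $(\theta,x)$ be a test pair of a child $P'$, and let $u$ satisfy (\ref{eq_ux}). By (R2), the set $T=S\cap(-\ell',\ell')\setminus\{0\}$ consists of removable sites, and $G'$ is a diagonal block of $G_{S\setminus T}$. Lemma \ref{lem_remove} bounds $G'$, Lemma \ref{lem_growth} and (\ref{eq_b}) bound $b'$, and Lemma \ref{lem_schur}(c) compares the two boxes. With all quantities taken at $(u,\theta,x)$, we obtain
\begin{equation}\label{eq_newbox}
\|G'\|\leq M',\qquad b'\leq2t',\qquad\|\ph'-\ph\|_1\leq\xi,\qquad|a'-a|\leq\xi .
\end{equation}

We need the last estimate for derivatives as well. Take $u=\tilde v$, $\theta\in(P')^{(2)}$ and $x=e'(\theta)$. By (\ref{eq_osc}), the oscillations of $\tilde v$ and $e'$ at scale $h'$ are at most $2Mh'/\tilde h\leq(M')^{-9}$. Work in the algebra of Taylor series at $\theta$, with the norm $|\cdot|_{\theta,h'}$. There, Lemma \ref{lem_pert}(a) gives $\|G'\|\leq2M'$, and Lemma \ref{lem_pert}(b) together with (\ref{eq_b}) gives $b\leq8t$. The function $a(\cdot,e'(\cdot))$ vanishes on $J$ by (\ref{eq_vtilde}). Hence Lemma \ref{lem_schur}(c) and (\ref{eq_xi}) show that
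\[
|a'(\cdot,e'(\cdot))|_{\theta,h'}\leq16M't\leq\xi .
\]

Apply Proposition \ref{prop_inverse} to $\tilde v$, with the parameters $\ell',M',h'$. This time $\Omega$ is the union of the arcs $(P')^{(2)}$ over all children of all cells, the cutoff equals $1$ on the arcs $J'$, $x=e'$, and $f=-a'(\cdot,e'(\cdot))$. We obtain a potential $v_{j+1}$ with
\begin{equation}\label{eq_vnext}
\|v_{j+1}-\tilde v\|_{h'}\leq4\xi,\qquad a'(\theta,e'(\theta))=0\ \mbox{ for the potential $v_{j+1}$ and all $\theta\in\textstyle\bigcup J'$.}
\end{equation}
In particular, $u=v_{j+1}$ satisfies (\ref{eq_ux}). By (\ref{eq_vtilde}) and (\ref{eq_vnext}),
\begin{equation}\label{eq_Cr}
\|\partial^r(v_{j+1}-v_j)\|_\infty\leq(r!)^2\left[(N')^{3r}\omega+4(M')^{10r}\xi\right],\qquad r\geq0 .
\end{equation}
Moreover, at each test pair $(\theta,x)$ of a child, (\ref{eq_newbox}) and Lemma \ref{lem_pert}(c) give
\begin{equation}\label{eq_cauchy}
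\|\ph'(v_{j+1},\theta,x)-\ph(v_j,\theta,E)\|_1\leq\xi+CM\omega\leq\omega^{2/3}.
\end{equation}

It remains to check the hypotheses at scale $j+1$.
\begin{itemize}
\item[(H1)] follows from (\ref{eq_vtilde}), (\ref{eq_vnext}), and (\ref{eq_Cr}) with $r\leq1$.
\item[(H2)] follows from (R1) and Lemma \ref{lem_remove}.
\item[(H3)] follows from (\ref{eq_newbox}) and (\ref{eq_cauchy}).
\item[(H4)] The first part is (\ref{eq_vnext}). By (\ref{eq_slope}), the values of $a(\cdot,E)$ for $v_j$ at $c'\pm\mu'/2$ have opposite signs and modulus at least $\mu'/2$. The values of $a'(\cdot,E')$ for $v_{j+1}$ differ from them by at most $9\omega$. This gives the second part.
\item[(H5)] By (R1) and Lemma \ref{lem_growth}, $\log|\cD_{(0,r'(\theta))}|\geq(j+1)^{-1/2}r'(\theta)$ for $\theta\in R'$. Now integrate, using Kac's formula $\int_{R'}r'=1$.
\end{itemize}
This completes the induction.

\section{Pure point spectrum}\label{sec_point}

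For fixed $r$, the logarithms of the two terms in brackets in (\ref{eq_Cr}) are at most
\[
6r\tau\sqrt{N_j}-\tfrac12N_j^{2/3}\qquad\mbox{and}\qquad\log4+N_j\Big(\frac{20r}j-\frac1{9\sqrt j}\Big).
\]
So the bounds (\ref{eq_Cr}) are summable in $j$, and $v_j$ converges in $C^\infty$ to a potential $v$. For every $j$, the potential $u=v$ satisfies the first condition in (\ref{eq_ux}). From now on $H_\theta$, $L$ and $\cN$ refer to $v$.

\subsection{The eigenvalue function}
Let $\Theta_j$ be the union of the arcs of scale $j$, and $\Theta:=\bigcap_j\Theta_j$. We have $\Theta_{j_0}=\T$. The children of a cell $P$ cover it up to a set of measure at most $8\mu+1/N'\leq130|P|/N$. Hence, for every cell of scale $j$,
\begin{equation}\label{eq_measure}
|\Theta\cap P|\geq(1-140/N_j)|P| .
\end{equation}
In particular, $\Theta$ is a Cantor set with $|\Theta|>1-\eta$.

For $\theta\in\Theta$, let $P_j(\theta)$ be the cell of scale $j$ containing $\theta$, and let $E_j(\theta)$ be its energy. By (\ref{eq_Eprime}), $E_j$ converges uniformly to a continuous function $\mathbf{E}$ on $\Theta$, with
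\begin{equation}\label{eq_Elimit}
|\mathbf{E}(\theta)-E_j(\theta)|\leq16N'd'+2\omega'\leq2\omega_j .
\end{equation}
The energies of two children of the same cell differ by at least $2d'>4\omega'$, and those of two cells of the first scale differ by at least $2$. So $\mathbf{E}$ is injective, and
\[
\cE:=\mathbf{E}(\Theta)
\]
is a Cantor set. For every $j$ it is covered by at most $16N_j$ intervals of length $4\omega_j$, so its Hausdorff dimension is zero.

\begin{prop}\label{prop_eigen}
There is $C_0$ such that, for every $\theta\in\Theta$, the equation $H_\theta\ph_\theta=\mathbf{E}(\theta)\ph_\theta$ has a solution with $\ph_\theta(0)=1$ and
\[
|\ph_\theta(n)|\leq C_0\exp\big(-|n|^{1/(7\tau)}\big).
\]
It depends continuously on $\theta\in\Theta$, as an element of $\ell^1(\Z)$.
\end{prop}

\begin{proof}
Let $\ph_j$ be the box solution of radius $\ell_j$ at $(v_j,\theta,E_j(\theta))$. The phase $\theta$ lies on the plateau of $P_j(\theta)$, so $a=0$ by (H4). By (\ref{eq_cauchy}), $\ph_j$ converges in $\ell^1$, uniformly in $\theta$. By (\ref{eq_residual}) and (H3), the limit $\ph_\theta$ is an eigenvector with eigenvalue $\mathbf{E}(\theta)$. Also $\|\ph_\theta\|_\infty\leq1$.

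It suffices to prove the decay for $N/6\leq|n|\leq N'/6$, where $N=N_j$ and $j$ is large. There $\ph_j(n)=0$, so
\[
|\ph_\theta(n)|\leq2\omega^{2/3}=2\exp\big(-\tfrac13N^{2/3}\big).
\]
This is enough when $|n|\leq N^{4\tau}$.

Let $|n|>N^{4\tau}$, and use the notation of Sec.~\ref{sec_step} with $P=P_j(\theta)$, $P'=P_{j+1}(\theta)$, $u=v$ and $x=\mathbf{E}(\theta)$. The restriction of $\ph_\theta$ to $S$ is annihilated by $F$. By (R2), all sites of $S$ within distance $|n|/2$ of $n$ are removable. By (\ref{eq_dominant}), at each of them $|\ph_\theta|$ is at most half of its maximum over the two neighboring sites of $S$. By (\ref{eq_return}), there are at least $\sqrt{|n|}/C$ such sites on either side of $n$. So $|\ph_\theta|\leq C2^{-\sqrt{|n|}/C}$ at the sites of $S$ closest to $n$. Since $\|G_S\|\leq2M$, we get
\[
|\ph_\theta(n)|\leq CM\,2^{-\sqrt{|n|}/C}.
\]
The claim follows, because $\log M\leq(\log|n|)^2$.
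\end{proof}

\subsection{Proof of Theorem \ref{thm_main} (i) and (ii)}
Let $\psi_\theta:=\ph_\theta/\|\ph_\theta\|_2$. For $\theta\in\T$, the vectors
\begin{equation}\label{eq_basis}
\psi_{\theta+m\alpha}(\cdot-m),\qquad m\in\Z,\quad\theta+m\alpha\in\Theta,
\end{equation}
are eigenvectors of $H_\theta$ with eigenvalues $\mathbf{E}(\theta+m\alpha)\in\cE$. These eigenvalues are distinct, so the vectors are orthonormal. Let $\Pi_\theta\leq1_\cE(H_\theta)$ be the orthogonal projection onto their closed span. For a Borel set $B$, translating the phase in each term gives
\begin{equation}\label{eq_doslower}
\cN(B)\geq\int_\T\langle\delta_0,\Pi_\theta1_B(H_\theta)\delta_0\rangle\,\ud\theta=\sum_m\int_{\mathbf{E}^{-1}(B)}|\psi_\theta(-m)|^2\,\ud\theta=|\mathbf{E}^{-1}(B)| .
\end{equation}
In particular $\cN(\cE)\geq|\Theta|>1-\eta$, which is (i).

We claim that $\cN(\cE)=|\Theta|$. For a cell $P$ of scale $j$, let $I_P$ be the open interval of radius $1/(4M)$ around its energy $E$. By (\ref{eq_Elimit}), these intervals cover $\cE$. Restrict $H_\theta$ to an interval $\Lambda=(m,m')$ with $m,m'\in S=S(\theta)$. The restriction $H_\Lambda$ has at most $\#(S\cap\Lambda)$ eigenvalues in $I_P$. Indeed, otherwise there would be a vector $y\neq0$, vanishing on $S$, with $\|(H_\Lambda-E)y\|_2\leq\|y\|_2/(4M)$. This contradicts the bound $\|G_S\|\leq2M$, which holds at $(v,E)$ by (H2) and Lemma \ref{lem_pert}(a).

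The normalized eigenvalue counting measures converge weakly to $\cN$ as $\Lambda$ grows, so $\cN(I_P)\leq|R|$. Summing over the cells, of which there are at most $16N_j$, we find
\[
\cN(\cE)\leq|\Theta_j|+32/N_j\longrightarrow|\Theta| .
\]
This proves the claim.

By the claim and (\ref{eq_doslower}), the projection $1_\cE(H_\theta)-\Pi_\theta$ annihilates $\delta_0$ for a.e.\ $\theta$. By covariance, for a.e.\ $\theta$ it annihilates every $\delta_n$. So for a.e.\ $\theta$ the vectors (\ref{eq_basis}) form a basis of the range of $1_\cE(H_\theta)$. Their decay is given by Proposition \ref{prop_eigen}. Finally, by (\ref{eq_measure}) a.e.\ orbit visits $\Theta\cap P$ for every cell $P$, so the eigenvalues are dense in $\cE$. \qed

\section{Vanishing of the Lyapunov exponent}\label{sec_LE}

We first show that the rates of the cells bound the exponent from above.

\begin{lemma}\label{lem_upper}
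For every $\theta_0\in\Theta$,
\[
L(\mathbf{E}(\theta_0))\leq\liminf_{j\to\infty}\lambda(P_j(\theta_0)).
\]
\end{lemma}

\begin{proof}
Let $x=\mathbf{E}(\theta_0)$ and $P=P_j(\theta_0)$. Let $A_r(\theta)$ be the transfer matrix of $H_\theta$ at the energy $x$ over the sites $0,\dots,r-1$. Cutting an orbit at its visits to $R$ and using the ergodic theorem, we get
\[
L(x)\leq\int_R\log\|A_{r(\theta)}(\theta)\|\,\ud\theta .
\]

Fix $\theta\in R$ and let $r=r(\theta)$. Up to sign, the entries of the transfer matrix over the sites $1,\dots,r-1$ are
\[
\cD_{(0,r)},\qquad\cD_{(1,r)},\qquad\cD_{(0,r-1)},\qquad\cD_{(1,r-1)} .
\]
The quotients of the last three by the first are principal minors of $\eps G_{S(\theta)}$ of order at most two, so they are bounded by $CM^2$. The site $0$ contributes a factor of norm at most $CM/\eps\leq CM^3$. By (\ref{eq_Elimit}) and Lemma \ref{lem_pert}(b), $\log|\cD_{(0,r)}|$ differs from $g(\theta)$ by at most $8rM\omega$. Since $|R|\leq1/N$ and $\int_Rr=1$, we conclude that
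\[
L(x)\leq\lambda(P)+8M\omega+\frac{C\log M}N .
\]
The last two terms tend to zero as $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main} (iii)]
Let $x=\mathbf{E}(\theta_0)$ with $\theta_0\in\Theta$, and write $P_j=P_j(\theta_0)$. The Thouless formula \cite{CS}, which holds at every energy, states that
\[
L(x)=\int\log|x-y|\,\ud\cN(y)-\log\eps .
\]
As $L(x)\geq0$ and $\cN$ has compact support, it follows from (\ref{eq_doslower}) that
\begin{equation}\label{eq_finite}
\int_\Theta\log^+\frac1{|\mathbf{E}(\theta)-x|}\,\ud\theta\leq\int\log^+\frac1{|y-x|}\,\ud\cN(y)<\infty .
\end{equation}

Suppose that $L(x)>0$. By Lemma \ref{lem_upper}, $\lambda(P_j)\geq2j^{-1/2}$ for all large $j$. So all these cells are active, and $d'=\exp(-N_j/j)$ in (\ref{eq_dprime}). By (\ref{eq_Elimit}),
\[
|\mathbf{E}(\theta)-x|\leq\exp\Big(-\frac{N_j}{2j}\Big),\qquad\theta\in\Theta\cap P_j .
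\]
The sets $\Theta\cap P_j\setminus P_{j+1}$ are pairwise disjoint, and by (\ref{eq_measure}) the $j$-th one has measure at least $1/(20N_j)$. It therefore contributes at least $1/(40j)$ to the left side of (\ref{eq_finite}). The sum over $j$ diverges, which is a contradiction. Hence $L(x)=0$.
\end{proof}

\appendix

\section{Proofs of Lemmas \ref{lem_pert} and \ref{lem_schur}}\label{app}

\begin{proof}[Proof of Lemma \ref{lem_pert}]
Part (a) is a Neumann series. For (b), take $y=\operatorname{tr}\log(1+X^{-1}W)$, defined by its power series, and use that the trace of an $n\times n$ matrix is at most $n$ times its norm. For (c), the perturbed box solution is $\ph-(X+W)^{-1}W\ph$. The matrix $(X+W)^{-1}$ is symmetric, so its norm on $\ell^1$ is at most $2M$. These arguments apply unchanged over a commutative Banach algebra.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem_schur}]
For $m\in S$, let $\ph_m^S:=\delta_m-\eps G_S(\delta_{m+1}+\delta_{m-1})$. This function agrees with $\delta_m$ on $S$, and $(H_\theta-x)\ph_m^S$ is supported on $S$, where it equals the $m$-th column of $F$.

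(a) Let $\Phi$ be the matrix with columns $\ph_m^S$, $m\in T$. Both $\Phi$ and its transpose have norm at most $1+\|G_S\|$. The block inversion formula reads $G_{S\setminus T}=G_S+\Phi F_T^{-1}\Phi^{\mathsf T}$, which gives the first claim. The second is Schur's determinant formula.

(b) Let $\psi$ be the box solution translated to $m$. It agrees with $\ph_m^S$ on $S$. By (\ref{eq_residual}), $(H_\theta-x)\psi=a\delta_m+z$, where $z$ is supported at the sites $m\pm\ell\notin S$ and $\|z\|_1=\eps b$. Hence $\ph_m^S-\psi=-G_Sz$, and the $m$-th column of $F$ is
\[
a\delta_m-1_S(H_\theta-x)G_Sz .
\]
Since $G_Sz$ vanishes on $S$, the last term has $\ell^1$ norm at most $2\eps\|G_Sz\|_1\leq\|G_S\|b$.

(c) In the same way, $\ph'-\ph=-G'z$ and $a'-a=\eps(\ph'-\ph)(1)+\eps(\ph'-\ph)(-1)$. These identities hold over any commutative algebra.
\end{proof}

\end{document}
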